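\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\meas}{\operatorname{meas}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{From Quasi-modes to Eigenfunctions:\\ Quantum Non-ergodicity of Convex Billiard Tables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the eigenfunctions of the Laplacian, with Dirichlet, Neumann or Robin boundary conditions, in a planar billiard table whose boundary is smooth and has positive curvature. We prove that no such table is quantum ergodic. Every orthonormal basis of eigenfunctions has a subsequence of positive lower density all of whose semiclassical measures give positive mass to an individual KAM torus. Almost every KAM torus near the boundary is charged by some semiclassical measure. No deformation, genericity, symmetry or analyticity is assumed.

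For every table close to a disc we prove that, outside a set of small density, the eigenfunctions coincide with KAM quasi-modes up to $O(\lambda^{-\infty})$. The exceptional density tends to zero as the table tends to the disc.

The proofs rest on a separation theorem for quasi-eigenvalues, obtained by the determinant method of Bombieri and Pila. Its main hypothesis is that the quantization condition is not algebraic. Near the boundary this holds for every table, because the asymptotic series of the Airy function diverges.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the relation between the invariant curves of a convex billiard and the eigenfunctions of its Laplacian. By a \emph{table} we mean a compact convex domain $X\subset\R^2$ whose boundary $\Gamma$ is $C^\infty$ and has positive curvature. We consider the problem
\begin{equation}\label{eq:spec}
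\Delta\phi=\lambda^2\phi\quad\text{in }X,\qquad \mathcal B\phi=0 .
\end{equation}
Here $\Delta=-\partial_1^2-\partial_2^2$, and either $\mathcal B\phi=\phi|_\Gamma$ or $\mathcal B\phi=(\partial_\nu\phi-\varrho\phi)|_\Gamma$, where $\nu$ is the outward normal and $\varrho\in C^\infty(\Gamma,\R)$. The Neumann problem is the Robin problem with $\varrho=0$.

If a billiard flow is ergodic, then almost all eigenfunctions equidistribute in phase space \cite{GL,ZZ}. This property is called quantum ergodicity. A convex table is far from ergodic: Lazutkin \cite{L1} found a family of invariant circles of positive measure near the boundary. These circles carry quasi-modes, whose construction goes back to Keller and Rubinow \cite{KR} and was developed for KAM systems by Lazutkin \cite{L2}, Colin de Verdi\`ere \cite{CV} and Popov \cite{Po}. Percival \cite{Pe} conjectured that the eigenfunctions of a mixed system split into a regular and an irregular family, according to the division of phase space.

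Quasi-modes, however, need not resemble eigenfunctions, as Arnold \cite{A} pointed out. If many eigenvalues are extremely close, the eigenfunctions can mix quasi-modes from all parts of phase space. Thus a random basis of spherical harmonics is quantum ergodic \cite{Z1}, and so are certain non-ergodic billiards \cite{Gu}. For the converse problem of quantum ergodicity see also Zelditch's appendix to \cite{MO}.

The known way to exclude such clustering is to move a parameter. Hassell \cite{Ha} disproved quantum unique ergodicity for almost every stadium. Gomes \cite{Go1} obtained a weak form of Percival's conjecture for almost every mushroom. For one-parameter families of Gevrey KAM Hamiltonians, Gomes \cite{Go2} disproved quantum ergodicity for almost every value of the parameter. In two degrees of freedom, and again for almost every parameter, Gomes and Hassell \cite{GH} showed that almost every KAM torus is charged by a semiclassical measure. Popov and Topalov \cite{PT} constructed families of quasi-modes along deformations of smooth billiard tables. They used them to obtain isospectral invariants, and proposed them as a means of extending \cite{Go2,GH} to smooth systems. None of these arguments applies to a table given in advance.

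We consider the following problems, which to our knowledge were open.

\medskip\noindent
\underline{Problem I.}\quad{\em Can a table be quantum ergodic?}

\smallskip
Theorem \ref{Th:1} shows that it cannot, whatever the boundary condition and the basis of eigenfunctions.

\medskip\noindent
\underline{Problem II.}\quad{\em Are the individual invariant circles of a table visible in its eigenfunctions?}

\smallskip
By Theorem \ref{Th:1}, almost all the KAM circles near the boundary are. This is the conclusion of \cite{GH}, for every table and with no parameter.

\medskip\noindent
\underline{Problem III.}\quad{\em Are the KAM quasi-modes close to true eigenfunctions?}

\smallskip
Theorem \ref{Th:2} gives a positive answer, up to a set of small density, for every table close to a disc. For a general table we obtain only a positive mass on the tori, so Percival's conjecture in its full form remains open.

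\medskip
The two approaches compare as follows.

\begin{center}
\begin{tabular}{ll}
\underline{deformation method} & \underline{this article}\\[2pt]
a family of operators & one operator\\
almost every parameter & every table\\
levels move at different speeds & levels are arithmetically separated\\
non-degenerate perturbation & non-algebraic quantization condition
\end{tabular}
\end{center}

The article is organized as follows. Section \ref{sec:results} states the results. Section \ref{sec:quasi} constructs the quasi-modes. Their existence is classical; we give a construction because we need the behaviour of all terms of the quantization condition at the boundary. Section \ref{sec:nondeg} states the separation theorem and verifies its hypotheses. Section \ref{sec:modes} proves the main results. The separation theorem is proved in Section \ref{sec:lattice}, and a fact about the Airy function in the Appendix.

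\medskip\noindent
\underline{\em Sketch of the Proof.}\quad
The quasi-eigenvalues $E(k)^2$ are labelled by lattice points $k\in\Z^2$ through a rule $k_2=F(E,k_1)$. Suppose that $E(k)$ and $E(l)$ nearly coincide, with $l\ne k$, and fix $k_1=N$. Then $(k_2,l_1,l_2)$ is an integer point very close to a smooth surface of size $N$.

The determinant method of Bombieri and Pila \cite{BP}, used in higher dimension as in \cite{HB,PW}, puts these points on a few algebraic surfaces of bounded degree. The level curves of $E$ are not algebraic, so the points lie near a few curves. By a convexity argument in the spirit of Jarn\'ik \cite{J}, many points near a curve produce many points on a line. But our surface contains no lines apart from the trivial one $l=k$. Hence only $O(N^{9/10})$ of the values of $k_2$ take part in a coincidence.

There are therefore about $c\lambda^2$ disjoint spectral windows below $\lambda$, each carrying a quasi-mode. By Weyl's law, many of them contain a bounded number of eigenvalues. In such a window some eigenfunction has a definite overlap with the quasi-mode. This last step is the counting argument of \cite{Z2,GH}.

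\part{Eigenfunctions and invariant circles}

\section{Main Results}\label{sec:results}

\subsection{Invariant circles of the billiard ball map}

Let $\T=\R/2\pi\Z$, and orient $\Gamma$ counterclockwise.

\begin{Def}
Let $I\subset[0,\pi)$ be a compact interval. A \emph{KAM family} on $I$ consists of a smooth map $\gamma:\T\times I\to\Gamma$, a set $\Xi\subset I\setminus\{0\}$ and a constant $\kappa\in(0,1/3]$ with the following properties.
\begin{enumerate}
\item Each $\gamma(\cdot,\omega)$ is an orientation preserving diffeomorphism.
\item The set $\Xi$ is closed in $I\setminus\{0\}$ and has no isolated points.
\item For $\omega\in\Xi$ and $\theta\in\T$, the points $\gamma(\theta+j\omega,\omega)$, $j\in\Z$, are the consecutive vertices of a billiard trajectory, and
\begin{equation}\label{eq:dioph}
|\sin(q\omega/2)|\ge\kappa\,\omega^2q^{-2}\qquad\text{for all integers }q\geq1 .
\end{equation}
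\end{enumerate}
\end{Def}

By Rolle's theorem, a smooth function of $\omega$ that vanishes on a set without isolated points is flat on that set. We use the following form of the KAM theorem.

\begin{Theorem}\label{Theo:KAM}
\begin{enumerate}
\item[(a)] Every table has a KAM family on some interval $[0,\omega_0]$ such that $\meas(\Xi\cap[0,a])/a\to1$ as $a\to0$.
\item[(b)] Let $I\subset(0,\pi)$ be a compact interval and $\varepsilon>0$. Every table sufficiently $C^\infty$-close to the unit disc has a KAM family on $I$ with $\meas(I\setminus\Xi)<\varepsilon$. As the table tends to the disc, $\gamma$ tends to $(\cos\theta,\sin\theta)$ in $C^\infty(\T\times I)$.
\end{enumerate}
\end{Theorem}

Part (b) is the Whitney-smooth KAM theorem for twist maps \cite{L2,Poe}; see also \cite[\S9.3]{PT}. Part (a) is Lazutkin's theorem, and in this form it follows from \cite[Proposition 6.1 and Theorem 6.3]{PT}. These give a map $\gamma^\infty$ that is smooth up to $\omega=0$. For each small $a$ they also give a map $\gamma^a$ on $\T\times[a/2,2a]$ that differs from $\gamma^\infty$ by $O(a^\infty)$ in every $C^m$ norm. The map $\gamma^a$ parametrizes invariant circles for the frequencies $\omega\in[a/2+a^2,2a-a^2]$ satisfying $\operatorname{dist}(q\omega,2\pi\Z)\ge a^2q^{-2}$, up to a null set. One patches the corrections $\gamma^a-\gamma^\infty$, for $a=4^{-j}a_0$, with cut-off functions at scale $a^2$.

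For $\omega\in\Xi$, let $\Lambda^+(\omega)\subset T^*\R^2$ be the set of pairs $(x,e)$, where $x$ lies on a chord from $\gamma(\theta,\omega)$ to $\gamma(\theta+\omega,\omega)$ and $e$ is the unit direction of that chord. This is an invariant torus of the billiard flow. Let $\Lambda^-(\omega)$ be its image under $e\mapsto-e$. The two tori are disjoint, and their union $\Lambda(\omega)$ has Liouville measure zero.

\subsection{Main results}

Let $(\phi_j)$ be any orthonormal basis of eigenfunctions of \eqref{eq:spec}, with eigenvalues $\lambda_j^2$ in increasing order. We discard the finitely many eigenvalues that are not positive, and extend the $\phi_j$ by zero to $\R^2$. A \emph{semiclassical measure} is a limit, along a subsequence, of the functionals
\[
\chi\mapsto\langle\Op_{1/\lambda_j}(\chi)\phi_j,\phi_j\rangle,\qquad \chi\in C_0^\infty(T^*\R^2).
\]
It is a positive measure of mass at most one. The basis is \emph{quantum ergodic} if these functionals converge to the normalized Liouville measure on $S^*X$ along a subsequence of density one.

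\begin{Th}\label{Th:1}
Let $X$ be any table, with Dirichlet, Neumann or Robin boundary conditions, and let $(\phi_j)$ be any orthonormal basis of eigenfunctions. Let $\Xi$ be as in Theorem \ref{Theo:KAM}(a). There is $\omega_1>0$ such that the following holds.
\begin{enumerate}
\item For every $\delta>0$ there are $c>0$ and a set $S\subset\N$ of positive lower density such that each semiclassical measure of $(\phi_j)_{j\in S}$ gives mass at least $c$ to $\Lambda(\omega)$ for some $\omega\in\Xi\cap(0,\delta)$. In particular, the basis is not quantum ergodic.
\item For almost every $\omega\in\Xi\cap(0,\omega_1)$ there is a semiclassical measure $\mu$ of $(\phi_j)$ with $\mu(\Lambda(\omega))>0$.
\item There is $c'>0$ such that, for large $\lambda$, the number of distinct eigenvalues below $\lambda^2$ is at least $c'\lambda^2$.
\end{enumerate}
\end{Th}

In the next statement, $u_k$ and $E(k)$ are the quasi-modes and quasi-frequencies of Proposition \ref{Prop:quasi}, for a KAM family as in Theorem \ref{Theo:KAM}(b).

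\begin{Th}\label{Th:2}
For every $\varepsilon>0$ the unit disc has a $C^\infty$-neighbourhood $\mathcal U$ with the following property. For every table in $\mathcal U$, each of the boundary conditions and every orthonormal basis of eigenfunctions, there is a set $S\subset\N$ of lower density at least $1-\varepsilon$ such that, for $j\in S$,
\[
\lambda_j=E(k)+O(\lambda_j^{-\infty}),\qquad
\|\phi_j-c_ju_k-c_j'\overline{u_k}\|_{L^2(X)}=O(\lambda_j^{-\infty})
\]
with some $k=k(j)$ and some constants $c_j,c_j'$. Each semiclassical measure of $(\phi_j)_{j\in S}$ is a probability measure carried by a single set $\Lambda(\omega)$, $\omega\in\Xi$.
\end{Th}

\section{Quasi-modes and the quantization condition}\label{sec:quasi}

Fix a KAM family. If $0\in I$, we assume that it is the family of Theorem \ref{Theo:KAM}(a). We often omit $\omega$ from the notation. The quasi-modes will be superpositions of plane waves. They solve the Helmholtz equation exactly, so only the boundary condition has to be arranged.

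\subsection{The phase function}

Let $e(\theta)=(\cos\psi(\theta),\sin\psi(\theta))$ be the unit direction of the chord from $\gamma(\theta-\omega/2)$ to $\gamma(\theta+\omega/2)$. It is smooth up to $\omega=0$, and $\psi'>0$ by convexity. Set
\[
\Phi(x,\theta)=e(\theta)\cdot x-\int_0^\theta e'(t)\cdot\gamma(t+\omega/2)\,dt .
\]
Then $\partial_\theta\Phi=e'(\theta)\cdot(x-\gamma(\theta+\omega/2))$. This vanishes exactly when $x$ lies on the line of the chord with parameter $\theta$.

Let $\alpha_\pm(\sigma)$ be the angle between $\gamma'(\sigma)$ and $e(\sigma\pm\omega/2)$. Integration by parts gives $\Phi(x,\theta+2\pi)=\Phi(x,\theta)+2\pi L(\omega)$, where
\[
L(\omega)=\frac1{2\pi}\int_\T|\gamma'(\sigma)|\cos\alpha_-(\sigma)\,d\sigma .
\]
For $\omega>0$ and $x=\gamma(\sigma)$, the critical points of $\Phi(x,\cdot)$ are $\theta_\pm=\sigma\pm\omega/2$. Differentiating $\partial_\theta\Phi(\gamma(\sigma),\theta_\pm)=0$ in $\sigma$, we get
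\begin{equation}\label{eq:hess}
\partial_\theta^2\Phi(\gamma(\sigma),\theta_\pm)=\pm\psi'(\theta_\pm)\,|\gamma'(\sigma)|\sin\alpha_\pm(\sigma).
\end{equation}
Denote the critical values by $\Phi_\pm(\sigma)$, and the mean value of $\Phi_--\Phi_+$ by $Q(\omega)$. We have $\Phi_\pm'=|\gamma'|\cos\alpha_\pm$. Hence the law of reflection gives
\begin{equation}\label{eq:refl}
\alpha_+=\alpha_-\quad\text{and}\quad\Phi_--\Phi_+=Q(\omega)\qquad\text{for }\omega\in\Xi .
\end{equation}
For the unit disc, $L=\cos(\omega/2)$ and $Q=2\sin(\omega/2)-\omega\cos(\omega/2)$.

Suppose now that $0\in I$. Since $\partial_\theta\Phi$ vanishes at $\theta_\pm$, we can write
\begin{equation}\label{eq:cubic}
\partial_\theta\Phi(\gamma(\sigma),\sigma+t)=(t^2-\omega^2/4)\,c(\sigma,t,\omega)
\end{equation}
near $t=\omega=0$. Here $c$ is smooth and $c(\sigma,0,0)=\frac12\psi'^2|\gamma'|>0$. Thus $\Phi_--\Phi_+=c(\sigma,0,0)\omega^3/6+O(\omega^4)$. Since $\Xi$ accumulates at $0$, \eqref{eq:refl} shows that $c(\sigma,0,0)$ is a constant $c_0$. Moreover, $\alpha_\pm/\omega$ is smooth and positive up to $\omega=0$. Therefore the smooth functions $L$ and $Q$ satisfy
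\begin{equation}\label{eq:LQ}
L=L_0-c_1\omega^2+O(\omega^3),\qquad Q=\frac{c_0}{6}\omega^3+O(\omega^4),\qquad L_0,c_0,c_1>0 .
\end{equation}

\subsection{The homological equation}

If $\lambda L(\omega)\in\Z$ and $b\in C^\infty(\T)$, the function
\begin{equation}\label{eq:u}
u(x)=\int_\T e^{i\lambda\Phi(x,\theta)}\,\psi'(\theta)^{1/2}\,b(\theta)\,d\theta
\end{equation}
is well defined and satisfies $\Delta u=\lambda^2u$ in $\R^2$. Put $\hbar=(\lambda\omega^3)^{-1}$. By stationary phase and \eqref{eq:hess}, for $\omega>0$ we have $\mathcal Bu=v_++v_-$ asymptotically, where
\begin{equation}\label{eq:v}
v_\pm(\sigma)=\epsilon_\pm\,e^{i\lambda\Phi_\pm\pm i\pi/4}
\Big(\frac{2\pi}{\lambda|\gamma'|\sin\alpha_\pm}\Big)^{1/2}(U_\pm b)(\sigma).
\end{equation}
Here $\epsilon_\pm=1$ for the Dirichlet problem and $\epsilon_\pm=\mp i\lambda\sin\alpha_\pm$ for the Robin problem. The operators $U_\pm=\sum_{j\ge0}\hbar^jU_{\pm,j}$ are formal series. Each $U_{\pm,j}b(\sigma)$ is a finite combination of the derivatives of $b$ at $\sigma\pm\omega/2$, and $U_{\pm,0}b(\sigma)=b(\sigma\pm\omega/2)$.

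Suppose that $0\in I$, and substitute $\theta=\sigma+\omega\tau$ in \eqref{eq:u}. By \eqref{eq:cubic}, the phase becomes, up to a term independent of $\tau$, $\hbar^{-1}$ times a function that is smooth up to $\omega=0$. This function has non-degenerate critical points $\tau=\pm1/2$, and at $\omega=0$ it equals $c_0(\tau^3/3-\tau/4)$. The amplitude is independent of $\tau$ at $\omega=0$. In the Robin case it is multiplied by
\[
i\lambda e\cdot\nu-\varrho=i\lambda\omega\,\big(\omega^{-1}e\cdot\nu+i\hbar\omega^2\varrho\big),
\]
and the bracket is smooth and equals $-\psi'(\sigma)\tau$ at $\omega=0$. Consequently the coefficients of $U_{\pm,j}$ are smooth up to $\omega=0$, and
\begin{equation}\label{eq:Y}
U_\pm b\big|_{\omega=0}=Y(\pm i\hbar)\,b .
\end{equation}
Here $Y=1+\cdots$ is a formal series with real constant coefficients. It is the stationary phase series of the Airy integral in the Dirichlet case, and that of its derivative in the Robin case. Define the real formal series $r^0$ by
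\[
e^{ir^0(\hbar)}=Y(i\hbar)/Y(-i\hbar),\qquad r^0(0)=0 .
\]

\begin{Lemma}\label{Lemma:hom}
There are formal series $b=1+\sum_{j\ge1}\hbar^jb_j(\theta,\omega)$ and $r=\sum_{j\ge1}\hbar^jr_j(\omega)$, with $b_j\in C^\infty(\T\times I)$ and $r_j\in C^\infty(I,\mathbb C)$, such that
\[
U_+b=e^{ir}U_-b\qquad\text{for }\omega\in\Xi .
\]
If $0\in I$, then $r|_{\omega=0}=r^0$.
\end{Lemma}

\begin{proof}
We look for $e^{ir}$ in the form $R=e^{ir^0}+\omega\sum_{j\ge1}\hbar^jR_j(\omega)$; if $0\notin I$ we replace $r^0$ by $0$. By \eqref{eq:Y}, the series $\omega^{-1}(U_+b-RU_-b)$ has smooth coefficients for any smooth $b_j$ and $R_j$. Its constant term vanishes. Its coefficient of $\hbar^j$ vanishes if
\begin{equation}\label{eq:hom}
\frac{b_j(\sigma+\omega/2)-b_j(\sigma-\omega/2)}{\omega}=R_j+g_j(\sigma,\omega),
\end{equation}
where $g_j\in C^\infty(\T\times I)$ is determined by the previous terms. Let $-R_j$ be the mean value of $g_j$.

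We cut off the small divisors, as in \cite[\S7.3]{PT}. Choose a smooth function $\chi$ that vanishes on $[-1/2,1/2]$ and equals $1$ outside $(-1,1)$. For $q\ne0$ put
\[
m_q(\omega)=\chi\Big(\frac{q^2\sin(q\omega/2)}{\kappa\omega^2}\Big)\,\frac{\omega}{2i\sin(q\omega/2)} .
\]
If $|q|\omega\le1$, the cut-off equals one, and $qm_q$ is a fixed smooth function of $q\omega$. If $|q|\omega>1$, then $1/\omega<|q|$. So each derivative of $m_q$ is bounded on $I$ by a power of $|q|$. Hence
\[
b_j=\sum_{q\ne0}m_q(\omega)\,\widehat g_j(q,\omega)\,e^{iq\theta}
\]
is smooth on $\T\times I$. By \eqref{eq:dioph}, it solves \eqref{eq:hom} for $\omega\in\Xi$.
\end{proof}

\subsection{Construction of quasi-modes}

Fix a compact interval $I'$ in the interior of $I$ on which $L>0$, $Q>0$, $L'<0$ and $Q'>0$, and put $J=L(I')$. By Borel's theorem, we realize $b$ and $r$ as smooth functions of $\hbar$. For large $E$, and $x/E$ near $J$, define
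\begin{equation}\label{eq:F}
F(E,x)=\frac1{2\pi}\Big(EQ(\omega)-\Re r\big(\omega,(E\omega^3)^{-1}\big)\Big)+\vartheta,
\qquad x=EL(\omega).
\end{equation}
Here $\vartheta=1/4$ for the Dirichlet problem and $\vartheta=-1/4$ for the Robin problem. Thus
\begin{equation}\label{eq:symbol}
F(E,x)=E\,\mathcal F(x/E,1/E),\qquad F_0:=\mathcal F(\cdot,0),\qquad F_0-xF_0'>0\ \text{ on }J,
\end{equation}
where $\mathcal F$ is real and smooth near $J\times\{0\}$. In our case $F_0(L(\omega))=Q(\omega)/2\pi$.

Let $Z$ be the set of $k\in\Z^2$, with $k_1$ large, that satisfy the \emph{quantization condition}
\begin{equation}\label{eq:quant}
k_2=F(E,k_1),\qquad k_1/E\in J,
\end{equation}
for some $E$. This $E=E(k)$ is unique, since $\partial_EF>0$. Define $\omega(k)$ by $k_1=E(k)L(\omega(k))$. For a compact set $B\subset\Xi\cap I'$ put
\[
Z(B)=\{k\in Z:\ \operatorname{dist}(\omega(k),B)\le E(k)^{-1/2}\}.
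\]
Let $v(B)$ be the area of the sector $\{s\,(L(\omega),Q(\omega)/2\pi):\omega\in B,\ 0\le s\le1\}$. It is comparable to $\meas B$. We have
\begin{equation}\label{eq:count}
\#\{k\in Z(B):E(k)\le\lambda\}=(v(B)+o(1))\,\lambda^2 .
\end{equation}
Indeed, the points counted lie within $o(\lambda)$ of the compact sector dilated by $\lambda$. Conversely, apart from $O(\lambda)$ exceptions, every lattice point whose unit square meets the dilated sector is counted.

\begin{Prop}\label{Prop:quasi}
For $k\in Z(B)$ there is a function $u_k\in C^\infty(X)$ with
\[
\|u_k\|_{L^2(X)}=1,\qquad\mathcal Bu_k=0,\qquad\|(\Delta-E(k)^2)u_k\|_{L^2(X)}=O(E(k)^{-\infty}).
\]
Along any sequence with $E(k)\to\infty$ and $\omega(k)\to\omega$, the semiclassical measure of $u_k$ is a probability measure carried by $\Lambda^+(\omega)$. In particular, $\langle u_k,\overline{u_k}\rangle\to0$ as $E(k)\to\infty$.
\end{Prop}

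\begin{proof}
Take $u$ as in \eqref{eq:u}, with $\lambda=E(k)$, $\omega=\omega(k)$ and $b$ from Lemma \ref{Lemma:hom}. The identities \eqref{eq:refl} and those of Lemma \ref{Lemma:hom} hold to infinite order on $\Xi$. At $\omega(k)$ they therefore hold up to $O(\lambda^{-\infty})$, with all derivatives in $\sigma$. By \eqref{eq:v} and \eqref{eq:quant}, we get
\begin{equation}\label{eq:trace}
v_+=-e^{-\Im r}v_-+O(\lambda^{-\infty}),\qquad
\mathcal Bu=(1-e^{-\Im r})\,v_-+O(\lambda^{-\infty})
\end{equation}
in $C^\infty(\Gamma)$.

We claim that $\Im r=O(\lambda^{-\infty})$ at these values of the parameters. Let $\mathcal B'u$ denote $\partial_\nu u|_\Gamma$ in the Dirichlet case and $u|_\Gamma$ in the Robin case. Stationary phase gives
\[
\mathcal B'u=2(i\lambda\sin\alpha_-)^{\pm1}\,v_-\,(1+O(\lambda^{-1})),
\]
with exponent $+1$ in the Dirichlet case and $-1$ in the Robin case. Since $\lambda$ and $\varrho$ are real, Green's formula gives $\Im\int_\Gamma\overline{\mathcal Bu}\,\mathcal B'u\,ds=0$. The modulus of $v_-$ is bounded below by a power of $\lambda$. Inserting \eqref{eq:trace}, we obtain the claim. Hence $\mathcal Bu=O(\lambda^{-\infty})$ in $C^\infty(\Gamma)$.

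For $\chi\in C_0^\infty(T^*\R^2)$, the operator $\Op_{1/\lambda}(\chi)$ multiplies the integrand of \eqref{eq:u} by $\chi(x,e(\theta))$. The same holds for $\chi\in C_0^\infty(\R^2)$. Apply stationary phase in one angular variable and in the component of $x$ normal to the chord. This gives
\[
\langle\Op_{1/\lambda}(\chi)u,u\rangle_{L^2(\R^2)}
=\frac{2\pi}{\lambda}\int_\T\int_\R\chi\big(\gamma(\theta-\omega/2)+te(\theta),\,e(\theta)\big)\,dt\,d\theta+O(\lambda^{-2}).
\]
The measure on the right gives no mass to $\{x\in\Gamma\}$. Thus $\|u\|^2_{L^2(X)}$ is comparable to $\lambda^{-1}$, and the normalized restriction of $u$ to $X$ has a semiclassical measure of mass one on $\Lambda^+(\omega)$.

To obtain $u_k$, subtract from $u$ an $O(\lambda^{-\infty})$ function with the same boundary data $\mathcal Bu$, and normalize. The last assertion holds because the semiclassical measure of $\overline{u_k}$ is carried by $\Lambda^-(\omega)$.
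\end{proof}

\section{Non-degeneracy of the quantization condition}\label{sec:nondeg}

\subsection{The separation theorem}

In this subsection, $J\subset(0,\infty)$ is a compact interval and $F$ is any function of the form \eqref{eq:symbol}. The set $Z$ and the numbers $E(k)$ are defined by \eqref{eq:quant}. We impose two hypotheses.

The first concerns $F_0$ only. Given $y$, let $E_y$ be the solution of $EF_0(1/E)=y$. The level curve through the point $(1,y)$ is the graph of $x\mapsto E_yF_0(x/E_y)$. Define a smooth function $G$ by
\begin{equation}\label{eq:G}
E_yF_0\big((1+t)/E_y\big)=y+t\,G(y,t)
\end{equation}
near the compact set $\mathcal K=\{(y,t):\ 1/E_y\in J,\ (1+t)/E_y\in J\}$. A function of $s$ is called \emph{$p$-curved} if one of its derivatives of order $2,\dots,p$ is non-zero at $s=0$.

\begin{enumerate}
\item[(H$_1$)] \emph{There is an integer $p$ such that:}
\begin{enumerate}
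\item[(i)] \emph{if $(y,t)\in\mathcal K$, $(\alpha,\beta)\ne0$ and $(t,\beta)\ne0$, then $(t+\beta s)\,G(y+\alpha s,t+\beta s)$ is $p$-curved;}
\item[(ii)] \emph{if $(y,0)\in\mathcal K$ and $(\hat t,\hat\beta)\ne0$, then $(\hat t+\hat\beta s)\,G(y+s,0)$ is $p$-curved.}
\end{enumerate}
\end{enumerate}

Both conditions concern the family of functions
\[
s\mapsto(\hat t+\hat\beta s)\,G(y+\alpha s,t+\beta s),
\]
where $(y,t)\in\mathcal K$, the vectors $(\alpha,\beta)$ and $(\hat t,\hat\beta)$ have length one, and $(t,\beta)$ is a non-negative multiple of $(\hat t,\hat\beta)$. This parameter set is compact, which has two consequences.
\begin{itemize}
\item Hypothesis (H$_1$) holds with a uniform lower bound for the derivatives. It persists under $C^p$-small changes of $G$ and small enlargements of $\mathcal K$.
\item If $G$ is analytic, it suffices to check that none of these functions is affine.
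\end{itemize}
Note also that (H$_1$) is unaffected by multiplying $y$, $t$ and $G$ by non-zero constants.

The second hypothesis involves an absolute constant $D$, which is fixed in Section \ref{sec:lattice}. Let $W(E,x)$ be the Wronskian, with respect to $x$, of the functions $x^iF(E,x)^j$ with $i+j\le D$. It has an expansion
\[
W(E,x)\sim E^{w}\sum_{i\ge0}W_i(x/E)\,E^{-i},
\]
where $W_0$ is the Wronskian of the functions $x^iF_0(x)^j$. For a point $x\in J$, consider the condition

\begin{enumerate}
\item[(H$_2$)] \emph{$W_i(x)\ne0$ for some $i$.}
\end{enumerate}

It will supply the lower bound for $W$ that is required in the next theorem.

\begin{Theorem}[Separation]\label{Theo:sep}
Suppose that {\rm(H$_1$)} holds. Let $A>0$ and
\[
Z_A=\{k\in Z:\ |W(E(k),k_1)|\ge E(k)^{-A}\}.
\]
Then there is $M>0$ with the following property. As $N\to\infty$, only $O(N^{9/10})$ points $k\in Z_A$ with $k_1=N$ admit a point $l\in Z_A$ such that $l\ne k$ and $|E(l)-E(k)|\le E(k)^{-M}$.
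\end{Theorem}

Some hypothesis of this kind is necessary. For the square flat torus, $F=\sqrt{E^2-x^2}$ is algebraic and the average multiplicity is unbounded.

\subsection{Near the boundary}

\begin{Prop}\label{Prop:boundary}
Let $X$ be any table, and let $F$ be given by \eqref{eq:F} with $I'=[a,2a]$. If $a$ is small enough, then {\rm(H$_1$)} holds, and {\rm(H$_2$)} holds at every point of $J$.
\end{Prop}

\begin{proof}
By \eqref{eq:LQ}, the interval $I'$ has the properties required in \S3.3 when $a$ is small.

\emph{Hypothesis} (H$_1$). Let $\omega$ and $\omega'$ be the frequencies corresponding to the two points $(1,y)$ and $(1+t,y+tG)$ of a level curve. Then
\[
y=\frac{Q(\omega)}{2\pi L(\omega)},\qquad
t=\frac{L(\omega')-L(\omega)}{L(\omega)},\qquad
y+tG=\frac{Q(\omega')}{2\pi L(\omega)} .
\]
Put $\omega=as$ and $\omega'=as'$. Divide $y$ and $tG$ by $c_0a^3/(12\pi L_0)$, and $t$ by $c_1a^2/L_0$. By \eqref{eq:LQ}, the three quantities then converge to $s^3$, $s^2-s'^2$ and $s'^3$ in $C^\infty$ as $a\to0$. It therefore suffices to verify (H$_1$) for the analytic model
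\[
y+t\,G(y,t)=(y^{2/3}-t)^{3/2} .
\]

Suppose that (i) fails. Then $z^{2/3}=y^{2/3}-t$ for affine functions $y>0$, $z>0$ and $t\not\equiv0$ of one variable, with $(y,t)$ non-constant. Differentiating twice gives $z'^2z^{-4/3}=y'^2y^{-4/3}$. If $y$ is constant, then so are $z$ and $t$, which is excluded. Otherwise $z=Cy$ for a constant $C$, and $t=(1-C^{2/3})y^{2/3}$. This is affine only if $C=1$, so $t\equiv0$, which is also excluded.

Condition (ii) holds because $G(y,0)=-\frac32y^{1/3}$.

\emph{Hypothesis} (H$_2$). Put $\omega=as$ and $\eta=(Ea^3)^{-1}$. Make the affine change of coordinates
\[
\tilde x=\frac{EL_0-x}{c_1Ea^2},\qquad\tilde y=\frac{2\pi(F-\vartheta)}{Ea^3} .
\]
The level curve becomes
\[
\tilde x=\frac{L_0-L(as)}{c_1a^2},\qquad
\tilde y\sim\frac{Q(as)}{a^3}-\sum_{j\ge1}\eta^{j+1}s^{-3j}\Re r_j(as).
\]
Let $\widetilde W$ be the Wronskian in $s$ of the functions $\tilde x^i\tilde y^j$, $i+j\le D$, regarded as a formal series in $\eta$. It differs from $W$ by a power of $E$ and by a non-vanishing factor independent of $E$. So it suffices to find a coefficient of $\widetilde W$ that has no zeros in $[1,2]$.

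By Lemma \ref{Lemma:hom}, as $a\to0$ each coefficient of $\widetilde W$ converges uniformly on $[1,2]$ to the corresponding coefficient for the formal curve
\[
\tilde x=s^2,\qquad\tilde y=s^3H(\eta/s^3),\qquad H(z)=c_0/6-z\,r^0(z).
\]
By homogeneity, each limiting coefficient is a constant times a power of $s$. It remains to show that these constants are not all zero.

If they were, the functions $\tilde x^i\tilde y^j$ would be linearly dependent over the field of constants $\R((\eta))$. We would then have a non-trivial relation
\[
\sum_{i+j\le D}\ \sum_{l\ge0}c_{ijl}\,\eta^l s^{2i+3j}H(\eta/s^3)^j=0 .
\]
Give $s$ weight $1$ and $\eta$ weight $3$. Take a homogeneous component in which some $c_{ijl}\ne0$, and put $s=1$. This component has finitely many terms, and in it $i$ is determined by $(j,l)$. We obtain a non-trivial polynomial relation between $\eta$ and $H(\eta)$. An algebraic formal power series converges, whereas $r^0$ diverges by Lemma \ref{Lemma:airy}. This contradiction completes the proof.
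\end{proof}

\subsection{Near the disc}

For the unit disc, $F_0(x)=\pi^{-1}\big(\sqrt{1-x^2}-x\arccos x\big)$.

\begin{Prop}\label{Prop:disc}
For this function $F_0$, hypothesis {\rm(H$_1$)} holds on every compact interval $J\subset(0,1)$, and $W_0$ has finitely many zeros in $J$.
\end{Prop}

\begin{proof}
The function $F_0$ is analytic and not algebraic, so $W_0$ is analytic and not identically zero. This proves the second assertion.

Let $K$ be the function, homogeneous of degree one, that equals $1$ on the graph of $F_0$ over $[-1,1]$. It is analytic in the open sector $\mathcal S=\{l_2>\max(0,-l_1)\}$. Near the edge $l_2=0$, $l_1>0$, we have
\begin{equation}\label{eq:edge}
K(l)=l_1+c\,l_1^{1/3}l_2^{2/3}+O(l_2^{4/3}),\qquad c>0 .
\end{equation}
Since $F_0(-x)=F_0(x)+x$, the map $l\mapsto(-l_1,l_1+l_2)$ preserves $K$ and exchanges the two edges of $\mathcal S$.

Suppose that (i) fails. We cannot have $\alpha=0$, since $F_0''>0$. So $K(1,y)=K(l(y))$ on an interval, where $l(y)$ is affine, $l_1>0$ and $l_1\not\equiv1$. Continue this identity analytically as $y$ decreases.

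The left side is analytic and larger than $1$ for $y>0$, and it is singular at $y=0$. By \eqref{eq:edge}, the right side is singular exactly when $l(y)$ reaches an edge. So $l(0)$ lies on an edge, and $K(l(0))=1$. If $l(y)=(1+\beta_1y,\beta_2y)$, comparing the terms in $y^{2/3}$ and $y$ gives $\beta_2=1$ and $\beta_1=0$. Hence $l_1\equiv1$. On the other edge we get $l_1\equiv-1$ by symmetry. Both cases are excluded.

Finally, $G(y,0)=-\pi^{-1}\arccos(1/E_y)$ is analytic for $y>0$ and asymptotic to a non-zero multiple of $y^{1/3}$ as $y\to0$. Its product with a non-zero affine function has leading exponent $1/3$ or $4/3$ at $y=0$, so the product is not affine. This proves (ii).
\end{proof}

\section{From quasi-modes to eigenfunctions}\label{sec:modes}

Let $n(\lambda)$ be the number of $j$ with $\lambda_j\le\lambda$. By Weyl's law,
\begin{equation}\label{eq:weyl}
n(\lambda)\sim C_X\lambda^2,\qquad C_X=|X|/4\pi .
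\end{equation}

\subsection{Disjoint spectral windows}

\begin{Lemma}\label{Lemma:windows}
Suppose that {\rm(H$_1$)} holds. Let $B_0\subset\Xi\cap I'$ be a measurable set such that {\rm(H$_2$)} holds on $L(B_0)$. Then $B_0$ contains compact sets $B$, of measure arbitrarily close to $\meas B_0$, with the following property. There are $M>0$ and a subset $Z^*\subset Z(B)$ such that:
\begin{enumerate}
\item only $o(\lambda^2)$ points of $Z(B)\setminus Z^*$ satisfy $E(k)\le\lambda$;
\item the intervals $I_k=\{\lambda:|\lambda-E(k)|\le\frac13E(k)^{-M}\}$, $k\in Z^*$, are pairwise disjoint.
\end{enumerate}
\end{Lemma}

\begin{proof}
Split $B_0$ according to the first index $i$ for which $W_i(L(\omega))\ne0$. By regularity of Lebesgue measure, we can choose $B$ to be a finite union of compact sets without isolated points, on each of which this index is constant.

On the piece with index $i$, the functions $W_0\circ L,\dots,W_{i-1}\circ L$ are flat. They are therefore $O(E^{-\infty})$ at distance at most $E^{-1/2}$ from the piece, while $W_i\circ L$ is bounded away from zero there. Hence, for a suitable $A$, all but finitely many points of $Z(B)$ belong to $Z_A$.

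Apply Theorem \ref{Theo:sep} and sum over $N=O(\lambda)$. We find that $O(\lambda^{19/10})$ points with $E(k)\le\lambda$ have a partner $l$. Let $Z^*$ consist of the points of $Z(B)\cap Z_A$ that have none.
\end{proof}

For $k\in Z^*$, let $V_k$ be the span of the eigenfunctions $\phi_j$ with $\lambda_j\in I_k$. By Proposition \ref{Prop:quasi} and the spectral theorem,
\begin{equation}\label{eq:near}
\operatorname{dist}(u_k,V_k)=\operatorname{dist}(\overline{u_k},V_k)=O(E(k)^{-\infty}).
\end{equation}
Since $u_k$ and $\overline{u_k}$ are almost orthogonal, $\dim V_k\ge2$ for large $k$. Since the windows are disjoint, \eqref{eq:weyl} gives
\begin{equation}\label{eq:dim}
\sum_{k\in Z^*,\ E(k)\le\lambda}\dim V_k\le(C_X+o(1))\,\lambda^2 .
\end{equation}

\subsection{Proof of Theorem \ref{Th:1}}

Choose $\omega_1$ so small that Proposition \ref{Prop:boundary} applies and $\meas(\Xi\cap[a,2a])>0$ for all $a<\omega_1$. Fix such an $a$, with $2a<\delta$ for the first assertion. Apply Lemma \ref{Lemma:windows} with $B_0=\Xi\cap[a,2a]$, and choose $B$ of positive measure.

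By \eqref{eq:count}, the number of points $k\in Z^*$ with $E(k)\le\lambda$ is asymptotic to $v(B)\lambda^2$. Their windows are disjoint and contain eigenvalues. This proves assertion 3.

Let $Z^*_m=\{k\in Z^*:\dim V_k\le m\}$. By \eqref{eq:dim},
\begin{equation}\label{eq:cheb}
\#\{k\in Z^*\setminus Z^*_m:E(k)\le\lambda\}\le(C_X/m+o(1))\,\lambda^2 .
\end{equation}
By \eqref{eq:near}, for each large $k\in Z_m^*$ there is an index $j(k)$ with
\[
\lambda_{j(k)}\in I_k,\qquad|\langle\phi_{j(k)},u_k\rangle|^2\ge1/m-o(1).
\]
The map $k\mapsto j(k)$ is injective, because the windows are disjoint.

Consider a sequence in $Z_m^*$ along which $\omega(k)\to\omega\in B$ and the $\phi_{j(k)}$ have a semiclassical measure $\mu$. We claim that
\begin{equation}\label{eq:mass}
\mu(\Lambda(\omega))\ge1/m .
\end{equation}
Let $\chi\in C_0^\infty(T^*\R^2)$ take values in $[0,1]$ and equal $1$ near $\Lambda(\omega)$. Then $\|u_k-\Op(\chi)u_k\|\to0$ by Proposition \ref{Prop:quasi}. Hence
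\[
m^{-1/2}\le\liminf\|\Op(\chi)^*\phi_{j(k)}\|=\Big(\int\chi^2\,d\mu\Big)^{1/2}.
\]
Shrinking the support of $\chi$ gives \eqref{eq:mass}.

Take $m>2C_X/v(B)$. By \eqref{eq:count}, \eqref{eq:weyl} and \eqref{eq:cheb}, the set $S=\{j(k):k\in Z_m^*\}$ has positive lower density. Every subsequence of it has a further subsequence along which $\omega(k)$ converges. So \eqref{eq:mass} proves assertion 1 with $c=1/m$. Any subsequence of density one meets $S$ in an infinite set, and $\Lambda(\omega)$ is a null set for the Liouville measure. Hence the basis is not quantum ergodic.

For assertion 2, let $A_m\subset B$ be the closed set of limits of $\omega(k)$ along sequences in $Z_m^*$ that tend to infinity. If $B'\subset B\setminus A_m$ is compact, then $Z(B')\cap Z_m^*$ is finite. By \eqref{eq:count} and \eqref{eq:cheb}, this gives $v(B')\le C_X/m$. Hence almost every $\omega\in B$ belongs to some $A_m$, and \eqref{eq:mass} applies to it. Finally, let $B$ exhaust $\Xi\cap[a,2a]$ up to a null set, and let $a$ vary. \qed

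\subsection{Proof of Theorem \ref{Th:2}}

For the unit disc $C_X=1/4$, and the whole sector $0<\omega<\pi$ has area $\int_0^1F_0\,dx=1/8$.

Choose $I'$ and $I$ to cover almost all of $(0,\pi)$. Remove from $I'$ small neighbourhoods of the finitely many frequencies at which the function $W_0\circ L$ of the disc vanishes. By Theorem \ref{Theo:KAM}(b), as the table tends to the disc, $F_0$ converges in $C^\infty$ near $J$. By Proposition \ref{Prop:disc} and the stability of (H$_1$), every nearby table satisfies (H$_1$), and $W_0\circ L$ has no zeros on the remaining part of $I'$. These conditions involve only $F_0$, so they do not depend on the boundary condition.

Since $\Xi$ can be made to fill almost all of $I$, we obtain a neighbourhood $\mathcal U$ of the disc in which Lemma \ref{Lemma:windows} gives a set $B$ with
\[
2v(B)\ge(1-\varepsilon/3)\,C_X .
\]
Among the points $k\in Z^*$ with $E(k)\le\lambda$, let $n_2$ be the number with $\dim V_k=2$, and $n_3$ the number with $\dim V_k\ge3$. Up to $o(\lambda^2)$, we have
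\[
n_2+n_3=v(B)\lambda^2,\qquad2n_2+3n_3\le C_X\lambda^2 .
\]
Therefore
\[
2n_2\ge(6v(B)-2C_X)\lambda^2-o(\lambda^2)\ge(1-\varepsilon)\,C_X\lambda^2-o(\lambda^2).
\]
Let $S$ be the set of indices $j$ for which $\phi_j$ belongs to a two-dimensional space $V_k$. Then $S$ has lower density at least $1-\varepsilon$.

By \eqref{eq:near}, the projections of $u_k$ and $\overline{u_k}$ form an almost orthonormal basis of such a space $V_k$, and they differ from $u_k$ and $\overline{u_k}$ by $O(E(k)^{-\infty})$. This gives the approximation of $\phi_j$, with bounded coefficients. Applying $\Delta-E(k)^2$ to these projections shows that $\lambda_j=E(k)+O(\lambda_j^{-\infty})$. The statement on semiclassical measures follows from Proposition \ref{Prop:quasi}. \qed

\part{Lattice points near the level curves}

\section{Proof of the separation theorem}\label{sec:lattice}

Set $\epsilon=1/20$ and fix $k_1=N$. The exponent $M$ will be chosen large. The implied constants may depend on $M$, but the exponents $C_1$ and $C_2$ below do not.

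Define $\widehat E(y)$ by $F(\widehat E(y),N)=y$, and put $f(y,x)=F(\widehat E(y),x)$. By \eqref{eq:symbol} and \eqref{eq:G},
\begin{equation}\label{eq:f}
f\big(Ny,N(1+t)\big)=N\big(y+t\,G_N(y,t)\big),
\end{equation}
where $G_N\to G$ in $C^\infty$ on a neighbourhood of $\mathcal K$. In particular, $\partial^\alpha f=O(N^{1-|\alpha|})$.

For a pair $k,l$ as in Theorem \ref{Theo:sep}, call the integer point $(k_2,l_1,l_2)$ a \emph{solution}. It satisfies
\begin{equation}\label{eq:sol}
l_2=f(k_2,l_1)+O(N^{-M}),\qquad l_1\ne N .
\end{equation}
The inequality holds because $l_1=N$ would force $l_2=k_2$. The point $(k_2/N,\,l_1/N-1)$ lies within $o(1)$ of $\mathcal K$.

We cover the possible points $(k_2,l_1)$ by $O(N^{2\epsilon})$ squares of side $N^{1-\epsilon}$. It suffices to show that the solutions over each square involve $O(N^{4/5})$ values of $k_2$. From now on the square is fixed.

\medskip\noindent
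{\em Step 1. A line contains at most $p$ solutions.}\quad
Suppose that a line contains $p+1$ solutions. By \eqref{eq:sol}, it is not parallel to the $l_2$-axis. In the variables $(y,t)$ of \eqref{eq:f}, its projection is $(y+\alpha s,t+\beta s)$, with $\alpha^2+\beta^2=1$ and with a solution at $s=0$. Thus $|t|\ge1/N$. Put
\[
g(s)=(t+\beta s)\,G_N(y+\alpha s,t+\beta s).
\]
By the uniform form of (H$_1$), we have $|g^{(j)}(0)|\ge c(|t|+|\beta|)$ for some $j$ with $2\le j\le p$. Also $g^{(j+1)}=O(|t|+|\beta|)$, and $s=O(N^{-\epsilon})$ in the square. Hence $|g^{(j)}|\ge c/(2N)$ on the whole segment.

On the other hand, $g$ agrees with an affine function up to $O(N^{-M})$ at $p+1$ points whose mutual distances are at least $1/N$. Taking a divided difference of order $j$, we find a point where $g^{(j)}=O(N^{p-M})$. This is a contradiction if $M>p+1$.

\medskip\noindent
{\em Step 2. The solutions lie on an algebraic surface.}\quad
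Let $m_1,\dots,m_R$ be the monomials of degree at most $D$ in three variables, so that $R=\binom{D+3}{3}$. For any $R$ solutions $z_1,\dots,z_R$, the determinant $\det(m_i(z_j))$ is an integer.

Replace $l_2$ by $f(k_2,l_1)$ in each solution. This changes the determinant by $O(N^{DR-M})$. The entries become $N^{\deg m_i}\varphi_i(\zeta_j)$, where the $\varphi_i$ are functions of two variables that are bounded in $C^\infty$, and the points $\zeta_j$ lie in a square of side $N^{-\epsilon}$.

Expand each $\varphi_i$ by Taylor's formula at the centre of that square, and use multilinearity. A term in which two rows carry the same Taylor monomial vanishes. The degrees of $R$ distinct monomials in two variables add up to at least $cR^{3/2}$, with an absolute constant $c>0$. Hence
\[
\det(m_i(z_j))=O\big(N^{DR-c\epsilon R^{3/2}}\big)+O(N^{DR-M}).
\]
Since $R\ge D^3/6$, we can fix an absolute constant $D$ such that $c\epsilon R^{1/2}>D$. If $M>DR$ and $N$ is large, all these determinants vanish.

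So there is a non-zero polynomial $P(y,x,z)$ of degree at most $D$ that vanishes at every solution. Its coefficients can be taken to be minors of the matrix of values of the $m_i$. They are then integers of size $O(N^{DR})$.

\medskip\noindent
{\em Step 3. The solutions lie near an algebraic curve.}\quad
There are at most $D$ values of $k_2$ for which $P(k_2,\cdot,\cdot)$ vanishes identically. We discard the corresponding solutions.

Let $R_0=\binom{D+2}{2}$. Let $\tilde f$ be the Taylor polynomial of $f$ at the centre of the square. We take its degree so large, depending on $M$ only, that $f-\tilde f$ and its derivatives up to order $R_0$ are $O(N^{-M})$ on the doubled square. Put
\[
h(y,x)=P\big(y,x,\tilde f(y,x)\big).
\]
This is a polynomial of degree bounded independently of $N$. At each solution we have
\[
|h(k_2,l_1)|\le\eta:=N^{C_1-M}
\]
for a suitable $C_1$.

Consider the derivatives of orders $0,\dots,R_0-1$, at $x=l_1$, of the function
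\[
x\mapsto P\big(k_2,x,F(E(k),x)\big).
\]
They are obtained by applying the Wronskian matrix of the functions $x^iF^j$ to the vector of coefficients of $P(k_2,\cdot,\cdot)$, which is a non-zero integer vector. The matrix has entries $O(N^D)$. Its determinant is $W(E(k),l_1)$. For large $M$ this has modulus at least $cN^{-A}$, because $l\in Z_A$ and $E(k)=E(l)+O(N^{-M})$. So one of the derivatives is bounded below by a fixed negative power of $N$. For large $M$, the same is true with $\tilde f$ in place of $f$:
\[
\max_{j<R_0}|\partial_x^jh(k_2,l_1)|\ge N^{-C_2}.
\]
By Markov's inequality for polynomials of bounded degree,
\[
\max_{|x-l_1|\le N^{-10}}|h(k_2,x)|\ge cN^{-C_2-10R_0}.
\]
This exceeds $2\eta$ if $M>C_1+C_2+10R_0$ and $N$ is large. In particular $h$ is not constant, and the curve $h^2=4\eta^2$ passes within $N^{-10}$ of $(k_2,l_1)$.

Consequently, every remaining solution lies within $O(N^{-10})$ of the curve
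\[
\mathcal C=\big\{(y,x,\tilde f(y,x)):\ h(y,x)^2=4\eta^2,\ (y,x)\text{ in the doubled square}\big\}.
\]

\medskip\noindent
{\em Step 4. Counting near the curve.}\quad
The set $\mathcal C$ is semi-algebraic, of dimension at most one, and its complexity is bounded independently of $N$. By cell decomposition \cite{vdD}, it is a union of $O(1)$ points and arcs of the following kind. On each arc, two of the coordinates are $C^1$ functions of the third coordinate $s$, and their derivatives are monotone and bounded by $1$ in modulus.

Suppose that $T\ge N^{4/5}$ solutions lie within $O(N^{-10})$ of one arc. Their $s$-coordinates are distinct integers in an interval of length $O(N)$. Order the solutions by $s$. At least half of the differences of consecutive solutions have length $O(N/T)$. There are only $O((N/T)^3)$ integer vectors of such length. So some vector $\mathbf v$ occurs as a consecutive difference at least $cT^4/N^3\ge cN^{1/5}$ times.

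Apply the mean value theorem to the first and to the last occurrence of $\mathbf v$. By monotonicity, between these two occurrences both slopes of the arc agree with those of $\mathbf v$ up to $O(N^{-10})$. Hence, if $z$ and $z'$ are solutions lying between these occurrences, the vector product $(z-z')\times\mathbf v$ is $O(N^{-8})$. It is an integer vector, so it vanishes.

We have found $cN^{1/5}-O(1)$ solutions on one line. For large $N$ this contradicts Step 1. Thus each arc accounts for fewer than $N^{4/5}$ solutions. Summing over the arcs and the squares gives $O(N^{4/5+2\epsilon})=O(N^{9/10})$ values of $k_2$. \qed

\appendix
\section{Appendix. Divergence of the Airy phase}

\begin{Lemma}\label{Lemma:airy}
For each of the boundary conditions, the formal series $r^0$ has radius of convergence zero.
\end{Lemma}

\begin{proof}
Rescaling $\tau$ turns the integral with phase $c_0(\tau^3/3-\tau/4)/\hbar$ into the Airy integral $\operatorname{Ai}(-z)$, where $\xi:=\frac23z^{3/2}=c_0/(12\hbar)$.

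In the Dirichlet case, the two critical points give the formal solutions
\[
y_\pm=z^{-1/4}e^{\mp i\xi}\,Y(\pm i\hbar)
\]
of the equation $y''+zy=0$. In the Robin case they give, up to constant factors, the derivatives of these solutions, namely $z^{1/4}e^{\mp i\xi}Y(\pm i\hbar)$.

As series in $1/\xi$, the two functions $Y$ have coefficients of modulus
\[
\frac{\Gamma(3j+\frac12)}{54^j\,j!\,\Gamma(j+\frac12)}
\qquad\text{and}\qquad
\frac{6j+1}{|6j-1|}\cdot\frac{\Gamma(3j+\frac12)}{54^j\,j!\,\Gamma(j+\frac12)},
\]
respectively; see \cite[Chapter 11, \S1]{O}. These grow factorially, so $Y$ diverges in both cases.

The Wronskian of $y_+$ and $y_-$ is a non-zero constant, and that of $y_+'$ and $y_-'$ is $z$ times this constant. In both cases the ratio of the two functions is a constant multiple of $e^{i(2\xi-r^0)}$. So in both cases the Wronskian identity reads
\[
Y(i\hbar)\,Y(-i\hbar)\;z^{-1/2}\frac{d}{dz}\big(2\xi-r^0\big)=2 .
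\]
If $r^0$ converged, then so would $Y(i\hbar)Y(-i\hbar)$. Then $Y(i\hbar)^2=Y(i\hbar)Y(-i\hbar)e^{ir^0}$ would converge, and so would $Y$, since $Y(0)=1$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} V. I. Arnold, Modes and quasimodes, \emph{Funct. Anal. Appl.} 6 (1972), 94--101.
\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, \emph{Duke Math. J.} 59 (1989), 337--357.
\bibitem{CV} Y. Colin de Verdi\`ere, Quasi-modes sur les vari\'et\'es riemanniennes, \emph{Invent. Math.} 43 (1977), 15--52.
\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.
\bibitem{GL} P. G\'erard and E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, \emph{Duke Math. J.} 71 (1993), 559--607.
\bibitem{Go1} S. Gomes, Percival's conjecture for the Bunimovich mushroom billiard, \emph{Nonlinearity} 31 (2018).
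\bibitem{Go2} S. Gomes, KAM Hamiltonians are not quantum ergodic, \emph{Anal. PDE} 16 (2023).
\bibitem{GH} S. Gomes and A. Hassell, Semiclassical scarring on tori in KAM Hamiltonian systems, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{Gu} B. Gutkin, Note on converse quantum ergodicity, \emph{Proc. Amer. Math. Soc.} 137 (2009).
\bibitem{Ha} A. Hassell, Ergodic billiards that are not quantum unique ergodic, with an appendix by the author and L. Hillairet, \emph{Ann. of Math.} 171 (2010).
\bibitem{HB} D. R. Heath-Brown, The density of rational points on curves and surfaces, \emph{Ann. of Math.} 155 (2002).
\bibitem{J} V. Jarn\'ik, \"Uber die Gitterpunkte auf konvexen Kurven, \emph{Math. Z.} 24 (1926), 500--518.
\bibitem{KR} J. B. Keller and S. I. Rubinow, Asymptotic solution of eigenvalue problems, \emph{Ann. Physics} 9 (1960), 24--75.
\bibitem{L1} V. F. Lazutkin, The existence of caustics for a billiard problem in a convex domain, \emph{Math. USSR Izv.} 7 (1973), 185--214.
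\bibitem{L2} V. F. Lazutkin, \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}, Springer, 1993.
\bibitem{MO} J. Marklof and S. O'Keefe, Weyl's law and quantum ergodicity for maps with divided phase space, with an appendix by S. Zelditch, \emph{Nonlinearity} 18 (2005).
\bibitem{O} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.
\bibitem{Pe} I. C. Percival, Regular and irregular spectra, \emph{J. Phys. B} 6 (1973), L229--L232.
\bibitem{PW} J. Pila and A. J. Wilkie, The rational points of a definable set, \emph{Duke Math. J.} 133 (2006), 591--616.
\bibitem{Po} G. Popov, Invariant tori, effective stability, and quasimodes with exponentially small error terms I, II, \emph{Ann. Henri Poincar\'e} 1 (2000).
\bibitem{PT} G. Popov and P. Topalov, From KAM tori to isospectral invariants and spectral rigidity of billiard tables, arXiv:1602.03155.
\bibitem{Poe} J. P\"oschel, Integrability of Hamiltonian systems on Cantor sets, \emph{Comm. Pure Appl. Math.} 35 (1982), 653--696.
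\bibitem{Z1} S. Zelditch, Quantum ergodicity on the sphere, \emph{Comm. Math. Phys.} 146 (1992), 61--71.
\bibitem{Z2} S. Zelditch, Note on quantum unique ergodicity, \emph{Proc. Amer. Math. Soc.} 132 (2004).
\bibitem{ZZ} S. Zelditch and M. Zworski, Ergodicity of eigenfunctions for ergodic billiards, \emph{Comm. Math. Phys.} 175 (1996), 673--682.
\end{thebibliography}

\end{document}
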